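\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

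\title{Supersingular Hecke modules which occur in no representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C08, 20G25, 22E50}

\begin{document}
\begin{abstract}
Let $F$ be any finite extension of $\Q_p$ with $p$ odd, and $G$ a split group over $F$ with irreducible root system.
We prove that, once the rank of $G$ is large enough, its pro-$p$-Iwahori Hecke algebra has a simple supersingular module which is not contained in the invariants of any smooth modulo $p$ representation.
The modules are explicit.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a split connected reductive group over a finite extension $F$ of $\Q_p$, $I(1)$ a pro-$p$-Iwahori subgroup and $C$ an algebraically closed field of characteristic $p$.
The simple modules of the pro-$p$-Iwahori Hecke algebra $\HH$ over $C$ are classified, and their duals and their twists by the Iwahori--Matsumoto involution are calculated in \cite{Abe}.
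One studies these modules because of two adjoint functors.
\begin{itemize}
\item A non-zero smooth representation $\pi$ of $G$ gives a non-zero right $\HH$-module $\pi^{I(1)}$.
\item A right $\HH$-module $M$ gives a smooth representation $M\otimes_\HH\XX$, where $\XX$ is the compact induction of the trivial character of $I(1)$.
\end{itemize}
We say that a simple module $M$ \emph{occurs} if it embeds into $\pi^{I(1)}$ for some smooth $\pi$, or equivalently if $M\otimes_\HH\XX\ne0$.
Does every simple module occur?

With complex coefficients the answer is yes.
Over $C$ the question is reduced to supersingular modules by \cite{AHV}.
For $\GL_2(F)$ these occur, by a construction of Pa\v{s}k\={u}nas \cite{Pas}, and for any $G$ at least one of them occurs \cite{HKV}.
The two functors are equivalences for $\GL_2(\Q_p)$ \cite{Oll09} and on a part of the category related to principal series \cite{AbeComp}, but not in general \cite{Oll09,Koz}.
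These failures of equivalence leave open whether a simple module can be missed altogether.
We show that this happens over every $p$-adic field with $p$ odd.

Let $q$ be the cardinality of the residue field of $F$ and $e$ the ramification index of $F/\Q_p$.

\begin{thm}\label{thm:main}
Assume that $p$ is odd.
Take a positive integer $c$ such that $p^{c+1}>2(ce+1)q^2$.
If the root system of $G$ is irreducible of rank at least $6(ce+1)q$, then there exists a simple supersingular $\HH$-module $M$ with $M\otimes_\HH\XX=0$.
\end{thm}

This follows from a criterion in type $A$ (Theorem~\ref{thm:criterion}).
Roughly, a module on which all the generators $T_s$ vanish does not occur if its torus character is concentrated at one embedding of the residue field and is small on every short arc of the affine Dynkin diagram.
The criterion has two further consequences for $\GL_n(F)$.
\begin{itemize}
\item The supersingular modules of dimension $n$ correspond to irreducible $n$-dimensional modulo $p$ Galois representations, numerically by Vign\'eras and Ollivier \cite{Vig05,Oll10} and functorially by Gro{\ss}e-Kl\"onne \cite{GK}.
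For $p$ odd and $n$ large, no assignment $\rho\mapsto\pi(\rho)$ can realize the module of each $\rho$ inside $\pi(\rho)^{I(1)}$ (Corollary~\ref{cor:galois}).
\item If $F/\Q_p$ is totally ramified and $n\ge6e+4$, then the failure takes place for a proportion of the torus characters which stays positive as $p\to\infty$ (Corollary~\ref{cor:generic}).
\end{itemize}
We do not classify the modules which occur.
Our method says nothing when $p=2$ or when the rank is small compared with $e$, and it concerns submodules of $\pi^{I(1)}$, not subquotients.

The idea of the proof is as follows.
The Hecke relations force an eigenvector $v$ to move polynomially, with small degree, along the negative simple affine root groups.
We prove that such degrees are subadditive in a unitriangular group over the Witt vectors (Proposition~\ref{prop:degree}), and apply this to a chain of roots which winds many times around the affine Dynkin diagram.
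The degree along the sum of the chain grows linearly with the number of turns.
On the other hand, since $F$ has characteristic zero, the order with which that root group acts on $v$ grows exponentially.

Some of the ingredients have classical models.
Recovering a module from rank one data is the theme of the universal presheaves of Ronan and Smith \cite{RS}; see \cite{Koh} for coefficient systems attached to $\HH$-modules.
The degeneration of a finite group to a Frobenius kernel is in the spirit of \cite{LN,Fri}.
The bound on degrees imitates the usual proof that a highest weight module which is integrable for each simple root has Weyl group invariant weights.

\subsection{Organization of this paper}
Section~\ref{sec:prelim} fixes the notation and translates the Hecke relations into degree conditions.
Section~\ref{sec:witt} contains the degree bound, whose main step is a symmetry proved in subsection~\ref{subsec:symmetry}.
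It does not involve $\HH$.
In Section~\ref{sec:vanishing} we treat $\SL_n$ first, then $\GL_n$, and finally the other types.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $\OO$ be the ring of integers of $F$, $\varpi$ a uniformizer, $\kappa=\F_q$ the residue field with $q=p^f$, and $[x]\in\OO$ the Teichm\"uller lift of $x\in\kappa$.
We fix an arbitrary embedding $\tau\colon\kappa\to C$ and put $\sigma=\tau^p$.
Thus $\tau(x)=\sigma(x)^{q/p}$.

\emph{We assume that $G$ is split with irreducible root system.}
Fix a split maximal torus $T$ and an alcove in its apartment, and let $I(1)$ be the corresponding pro-$p$-Iwahori subgroup.
For each affine root $\beta$ we have a homomorphism $\varphi_\beta\colon\SL_2(\OO)\to G$ which maps the upper and the lower unipotent subgroups onto the affine root groups of $\beta$ and $-\beta$.
It is unique up to composition with conjugation by $\diag(u,1)$, $u\in\OO^\times$.
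Let $S_\aff$ be the set of simple affine reflections.
For $s\in S_\aff$ let $\alpha_s$ be the simple affine root and put $n_s=\varphi_{\alpha_s}\mat01{-1}0$.

The algebra $\HH$ has the Iwahori--Matsumoto basis $\{T_w\}$, and it acts on $\pi^{I(1)}$ by $vT_w=\sum_{g\in I(1)\backslash I(1)wI(1)}g^{-1}v$.
In particular,
\begin{equation}\label{eq:action}
vT_t=t^{-1}v\quad(t\in T(\kappa)),\qquad
vT_{n_s}=\sum_{t\in\kappa}\varphi_{\alpha_s}\mat{[t]}{-1}10v.
\end{equation}
For an $\HH$-module $M$ we have
\begin{equation}\label{eq:adjunction}
\Hom_G(M\otimes_\HH\XX,\pi)\simeq\Hom_\HH(M,\pi^{I(1)}).
\end{equation}

\subsection{Supersingular modules}\label{subsec:supersingular}
Let $T'\subset T(\kappa)$ be the subgroup generated by the images of the coroots.
Let $\HH_\aff$ be the subalgebra generated by $T_t$ $(t\in T')$ and $T_{n_s}$ $(s\in S_\aff)$.
For a character $\chi$ of $T'$, we have a character $\Xi_\chi$ of $\HH_\aff$ given by
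\[
\Xi_\chi(T_t)=\chi(t)^{-1},\qquad\Xi_\chi(T_{n_s})=0.
\]
In the notation of \cite[Section~2]{Abe} this is $\Xi_{J,\chi^{-1}}$ with $J=S_{\aff,\chi^{-1}}$, the set of $s$ such that $\chi\circ\alpha_s^\vee$ is trivial.

We use the following part of the classification \cite{Oll14}, \cite[Theorem~1.6]{Vig17}.
Assume that $\chi\ne1$.
Let $\Omega(1)$ be the group of length zero elements of the pro-$p$ Weyl group, and $\Omega(1)_\Xi$ the stabilizer of $\Xi=\Xi_\chi$.
Take a simple $C[\Omega(1)_\Xi]$-module $V$ on which $T'$ acts through $\chi^{-1}$.
Then
\begin{equation}\label{eq:module}
M=(\Xi\otimes V)\otimes_{\HH_\aff C[\Omega(1)_\Xi]}\HH
\end{equation}
is a simple supersingular module, and it contains $\Xi_\chi$.
By \eqref{eq:adjunction}, we have $M\otimes_\HH\XX=0$ as soon as no smooth representation contains a non-zero $I(1)$-fixed $\Xi_\chi$-eigenvector.

\subsection{Rank one}
\begin{defn}\label{defn:type}
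Let $\beta$ be an affine root and $0\le b\le p-2$.
We say that a vector $v$ in a representation of $G$ has \emph{type $b$ at $\beta$} if, for the action of $\SL_2(\OO)$ through $\varphi_\beta$,
\begin{enumerate}
\item $v$ is fixed by the matrices which are upper unipotent modulo $\varpi$,
\item $\diag([x],[x]^{-1})v=\tau(x)^bv$ for all $x\in\kappa^\times$,
\item $\sum_{t\in\kappa}\mat{[t]}{-1}10v=0$.
\end{enumerate}
\end{defn}
This does not depend on the choice of $\varphi_\beta$.
By \eqref{eq:action}, an $I(1)$-fixed $\Xi_\chi$-eigenvector has type $b$ at $\alpha_s$ whenever $\chi\circ\alpha_s^\vee=\tau^b$.

The next lemma is a special case of the known structure of the principal series of $\SL_2(\kappa)$ \cite{BS}.
We give a direct proof.

\begin{lem}\label{lem:rank one}
Assume that $v$ has type $b$ at $\beta$.
Then the function $t\mapsto\varphi_\beta\mat10t1v$ on $\OO$ is a polynomial in $\sigma(t\bmod\varpi)$ of degree at most $bq/p$.
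If $b=0$, then $\varphi_\beta(\SL_2(\OO))$ fixes $v$.
\end{lem}
\begin{proof}
By (1), $\SL_2(\OO)$ acts on the representation generated by $v$ through $\SL_2(\kappa)$, and $gv$ depends only on the first column $y$ of $g\in\SL_2(\kappa)$.
We write $gv=h(y)$.
Identify $\kappa$ with a subfield of $C$ by $\sigma$ and put $a=bq/p\le q-2$.
By (2) and (3), we have
\[
h(xy)=x^ah(y)\quad(x\in\kappa^\times),\qquad
\sum_{t\in\kappa}h(ty+y')=0\quad\text{if }\det(y,y')=1.
\]
If $b=0$, then $h$ is a function on the projective line whose sum over the complement of any point is zero.
Each value is therefore equal to the total sum, so $h$ is constant.

Assume that $b>0$ and write $h(1,t)=\sum_{j=0}^{q-1}t^jh_j$.
Taking $y=(1,z)$, $y'=(0,1)$ and $u=t^{-1}$, we get
\[
h(0,1)=-\sum_{u\in\kappa}u^{q-1-a}h(1,z+u)=\sum_{j=a}^{q-1}\binom jaz^{j-a}h_j
\]
for all $z\in\kappa$.
Hence $\binom jah_j=0$ for $a<j\le q-1$.
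The top $p$-adic digit of such $j$ is at least $b$, and it is the only position where $a$ has a non-zero digit.
By Lucas' theorem $\binom ja\ne0$ in $C$.
Therefore $h_j=0$ for $j>a$.
\end{proof}

\section{Degrees over the Witt vectors}\label{sec:witt}
\subsection{Statement}
Let $\WW$ be the ring scheme of Witt vectors, with coordinates $t=(t_0,t_1,\dots)$, and put $R=\WW(\kappa)\subset\OO$.
We give $t_c$ the \emph{weight} $p^c$.
A polynomial is \emph{reduced} if each exponent is less than $q$.
Any locally constant function from $R$ to a $C$-vector space is uniquely a reduced polynomial in $\sigma(t_0),\sigma(t_1),\dots$.
The \emph{weight} of the function is the largest weight of a monomial in this polynomial.
A function of weight less than $p^c$ does not involve $t_c,t_{c+1},\dots$, so it is constant on $p^cR$.

Let $m\ge3$ and let $U_m$ be the group of upper unitriangular matrices of size $m$.
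Put $u_i(t)=1+tE_{i,i+1}$.

\begin{prop}\label{prop:degree}
Let $\lambda_1,\dots,\lambda_{m-1}$ be non-negative integers such that
\begin{equation}\label{eq:small}
\lambda_i+\lambda_{i+1}<q-q/p\qquad(1\le i\le m-2).
\end{equation}
Let $v$ be a vector in a smooth representation of $U_m(R)$ over $C$.
Assume that, for each $i$, the function $t\mapsto u_i(t)v$ is a polynomial in $\sigma(t_0)$ of degree at most $\lambda_i$.
Then $t\mapsto(1+tE_{1m})v$ has weight at most $\lambda_1+\dots+\lambda_{m-1}$.
\end{prop}

The proof occupies the rest of this section.
We reduce it to a statement on a Frobenius kernel (Lemma~\ref{lem:symmetry}) and then prove that statement.

\subsection{Passage to the Frobenius kernel}
From now on schemes are over $C$, and an identity involving points means an identity for the universal points.
Let $\WW^\circ\subset\WW$ be the kernel of the $f$-th power of the Frobenius.
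It is an ideal of $\WW$, and $C[\WW^\circ]=C[t_0,t_1,\dots]/(t_0^q,t_1^q,\dots)$.
Put $\UU=U_m(\WW)$ and let $\UU^\circ$ be the subgroup of matrices whose entries above the diagonal are in $\WW^\circ$.

Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\Z^m$ and $\gamma_i=\varepsilon_i-\varepsilon_{i+1}$.
We give the $c$-th Witt coordinate of the $(k,l)$-entry the \emph{multidegree} $p^c(\varepsilon_k-\varepsilon_l)$.
Recall that $(x+y)_c$ is isobaric of weight $p^c$ in $(x,y)$, and that $(xy)_c$ is isobaric of weight $p^c$ in $x$ and in $y$ separately.
Hence the group law of $\UU$ is homogeneous for the multidegree.

Let $V_i\subset C[\WW^\circ]$ be the span of $1,t_0,\dots,t_0^{\lambda_i}$.
Note that $\lambda_i<q$.
Let $\Sol$ be the space of $\phi\in C[\UU^\circ]$ which satisfy
\begin{equation}\label{eq:Ci}
\phi(gu_i(t))\in C[\UU^\circ]\otimes V_i\qquad(g\in\UU^\circ,\ t\in\WW^\circ)\tag{$\mathrm{C}_i$}
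\end{equation}
for all $i$.
This is a multigraded subspace, say $\Sol=\bigoplus_\nu\Sol_\nu$.
Put
\[
\lambda=(\lambda_1+\dots+\lambda_{m-1},\ \lambda_2+\dots+\lambda_{m-1},\ \dots,\ \lambda_{m-1},\ 0)\in\Z^m.
\]

\begin{lem}\label{lem:symmetry}
The set $\{\lambda-\nu\mid\Sol_\nu\ne0\}$ is stable under the permutations of the coordinates.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:degree}, assuming Lemma~\ref{lem:symmetry}]
Suppose that $\Sol_\nu\ne0$ and write $\nu=\sum_i\nu_i\gamma_i$, so that $\nu_i\ge0$.
The last coordinate of $\lambda-\nu$ is $\nu_{m-1}\ge0$.
This holds for each element of the set in the lemma, hence all coordinates of $\lambda-\nu$ are non-negative.
The first coordinate gives
\begin{equation}\label{eq:bound}
\nu_1\le\lambda_1+\dots+\lambda_{m-1}.
\end{equation}

Let $\ell$ be a linear form on the representation, and let $\phi\in C[\UU]$ be the reduced polynomial which represents the function $g\mapsto\ell(gv)$ on $U_m(R)$ via $\sigma$.
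We may assume that $\phi\ne0$.
Order the multidegrees lexicographically by $(\nu_1,\dots,\nu_{m-1})$, and let $\phi_\nu$ be the non-zero component of $\phi$ of the largest multidegree.

The reduced polynomial of the function $(g,t)\mapsto\ell(gu_i(t)v)$ is obtained from the polynomial $\phi(gu_i(t))$ by repeatedly replacing the $q$-th power of a variable with the variable itself.
Each replacement lowers the multidegree strictly.
Therefore its component of multidegree $\nu$ is $\phi_\nu(gu_i(t))$ with the non-reduced monomials deleted.
By the assumption on $v$, it involves $t$ only through $1,t_0,\dots,t_0^{\lambda_i}$.
Thus the image of $\phi_\nu$ in $C[\UU^\circ]$ satisfies \eqref{eq:Ci} for all $i$.
This image is non-zero because $\phi_\nu$ is reduced.

Hence \eqref{eq:bound} holds for $\nu$, and so for the multidegree of every monomial of $\phi$.
For a monomial in the coordinates of the $(1,m)$-entry, the coefficient of $\gamma_1$ in the multidegree is the weight.
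Therefore $\ell((1+tE_{1m})v)$ has weight at most $\sum_i\lambda_i$.
Since $\ell$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Distributions on $\WW^\circ$}
The homogeneous components of $C[\WW^\circ]$ for the weight are finite-dimensional.
Let $D=\bigoplus_{w\ge0}D_w$ be the graded dual.
The addition of $\WW^\circ$ makes $D$ a commutative graded algebra with $D_0=C$.
Since $(t+t')_0=t_0+t_0'$, the annihilator $V_j^\perp\subset D$ of $V_j$ is a graded ideal.

\begin{lem}\label{lem:generators}
The ideal $V_j^\perp$ is generated by homogeneous elements of weight at most $\lambda_j+q/p$.
\end{lem}
\begin{proof}
We first show that the algebra $D$ is generated in weights at most $q/p$.
By duality, we have to show that any homomorphism $h\colon\WW^\circ\to\mathbb{G}_a$ has weight at most $q/p$.
The Verschiebung of a commutative affine group scheme is functorial.
It is zero on $\mathbb{G}_a$, and it is the shift $t\mapsto(0,t_0,t_1,\dots)$ on $\WW$, hence on $\WW^\circ$ \cite[IV, \S3 and V, \S1]{DG}.
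Therefore $h(0,t_1,t_2,\dots)=0$.
Since $t=(t_0,0,\dots)+(0,t_1,t_2,\dots)$, the function $h$ is an additive element of $C[t_0]/(t_0^q)$.
It is thus a linear combination of $t_0,t_0^p,\dots,t_0^{q/p}$.

Now $V_j^\perp$ contains $D_w$ for all $w>\lambda_j$.
If $w>\lambda_j+q/p$, then $D_w$ is spanned by products of a generator of $D$ and an element of weight $w'$ with $\lambda_j<w'<w$.
The lemma follows by induction on $w$.
\end{proof}

\subsection{The symmetry}\label{subsec:symmetry}
We prove Lemma~\ref{lem:symmetry}.
Fix $i$ and let $r_i$ be the transposition $(i\ i+1)$.
It is enough to show that the set in the lemma is stable under $r_i$.

Let $\KK^\circ\subset\UU^\circ$ be the normal subgroup defined by the vanishing of the $(i,i+1)$-entry.
An element of $\UU^\circ$ is uniquely $ku_i(x)$ with $k\in\KK^\circ$ and $x\in\WW^\circ$.
A function $\phi$ satisfies \eqref{eq:Ci} if and only if
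\[
\phi(ku_i(x))=\sum_{a=0}^{\lambda_i}\phi_a(k)x_0^a
\]
for some $\phi_a\in C[\KK^\circ]$.
Such functions correspond bijectively to the binary forms
\[
\Psi(k;X,Y)=\sum_{a=0}^{\lambda_i}\phi_a(k)X^aY^{\lambda_i-a}.
\]
We express the conditions $(\mathrm{C}_j)$ for $j\ne i$ in terms of $\Psi$.

If $|j-i|\ge2$, then $u_j(t)$ commutes with $u_i(x)$.
Hence $(\mathrm{C}_j)$ holds if and only if
\begin{equation}\label{eq:far}
\phi_a(ku_j(t))\in C[\KK^\circ]\otimes V_j\quad\text{for all }a.
\end{equation}
For $j=i\pm1$, define homomorphisms $\eta_j\colon\WW^\circ\times\WW^\circ\to\KK^\circ$ by
\[
\eta_{i+1}(z,z')=1+zE_{i,i+2}+z'E_{i+1,i+2},\qquad
\eta_{i-1}(z,z')=1+z'E_{i-1,i}-zE_{i-1,i+1}.
\]
Then $u_i(x)u_j(t)=\eta_j(xt,t)u_i(x)$.
For $k\in\KK^\circ$, $t\in\WW^\circ$ and $x,y$ in the \emph{whole} scheme $\WW$, put
\[
\Theta_j(k,x,y,t)=\Psi(k\eta_j(xt,yt);x_0,y_0).
\]
This makes sense because $\WW^\circ$ is an ideal.

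\begin{claim}
For $j=i\pm1$, the condition $(\mathrm{C}_j)$ holds if and only if
\begin{equation}\label{eq:near}
\Theta_j\in C[\KK^\circ\times\WW\times\WW]\otimes V_j.
\end{equation}
\end{claim}
Put $\Theta(k,x,t)=\Theta_j(k,x,1,t)$.
For $x\in\WW^\circ$ we have $\phi(ku_i(x)u_j(t))=\Theta(k,x,t)$.
Hence \eqref{eq:near} implies $(\mathrm{C}_j)$.

Conversely, assume $(\mathrm{C}_j)$.
For $\delta\in D$, let $\langle\delta,\Theta\rangle\in C[\KK^\circ\times\WW]$ be the result of applying $\delta$ in the variable $t$.
If $\delta\in V_j^\perp$, then $\langle\delta,\Theta\rangle$ lies in the ideal generated by $x_0^q,x_1^q,\dots$.

Each $(xt)_c$ has the same weight in $x$ as in $t$.
So, in each monomial of $\phi_a(k\eta_j(xt,t))$, the weight in $x$ is at most the weight in $t$.
Therefore, for $\delta\in D_w$, the weight of $\langle\delta,\Theta\rangle$ in $x$ is at most $w+\lambda_i$.
If $w\le\lambda_j+q/p$, this is less than $q$ by \eqref{eq:small}.
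Since each $x_c^q$ has weight at least $q$, we get $\langle\delta,\Theta\rangle=0$ for all the generators $\delta$ of $V_j^\perp$ given by Lemma~\ref{lem:generators}.

The identity
\[
\Theta(k,x,t+t')=\Theta(k\eta_j(xt',t'),x,t)
\]
shows that $\{\delta\in D\mid\langle\delta,\Theta\rangle=0\}$ is an ideal.
It therefore contains $V_j^\perp$, which means that $\Theta\in C[\KK^\circ\times\WW]\otimes V_j$.

After inverting $y_0$, the Witt vector $y$ is a unit and
\[
\Theta_j(k,x,y,t)=y_0^{\lambda_i}\,\Theta(k,x/y,yt).
\]
As a function of $t$, the right hand side is a polynomial of degree at most $\lambda_j$ in $(yt)_0=y_0t_0$.
Since $y_0$ is not a zero divisor in $C[\KK^\circ\times\WW\times\WW]$, we get \eqref{eq:near}.
This proves the claim.

\medskip
Let $\dot r$ be the matrix with the block $\mat0{-1}10$ in the rows and columns $i,i+1$, and the identity elsewhere.
It normalizes $\KK^\circ$ and commutes with $u_j(t)$ for $|j-i|\ge2$.
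For $j=i\pm1$, we have $\dot r\eta_j(z,z')\dot r^{-1}=\eta_j(-z',z)$.

Take $0\ne\phi\in\Sol_\nu$ with the form $\Psi$.
Let $\phi'\ne0$ be the function which corresponds to
\[
\Psi'(k;X,Y)=\Psi(\dot rk\dot r^{-1};-Y,X).
\]
It satisfies \eqref{eq:Ci} by construction, and \eqref{eq:far} since $\phi$ does.
For $j=i\pm1$ we have
\[
\Theta_j'(k,x,y,t)=\Theta_j(\dot rk\dot r^{-1},-y,x,t),
\]
so it also satisfies \eqref{eq:near}.
Hence $\phi'\in\Sol$.

The multidegree of $\phi_a$ is $\nu-a\gamma_i$, and $\phi'_{\lambda_i-a}(k)=(-1)^a\phi_a(\dot rk\dot r^{-1})$.
Thus $\phi'$ is homogeneous of multidegree
\[
\nu'=r_i(\nu-a\gamma_i)+(\lambda_i-a)\gamma_i=r_i(\nu)+\lambda_i\gamma_i.
\]
We conclude that $\lambda-\nu'=r_i(\lambda-\nu)$.
This proves Lemma~\ref{lem:symmetry}, and with it Proposition~\ref{prop:degree}.
\qed

\section{Vanishing}\label{sec:vanishing}
\subsection{The group $\SL_n$}
Let $G=\SL_n(F)$ with $n\ge3$.
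Let $I(1)$ be the group of integral matrices which are upper unipotent modulo $\varpi$.
For integers $i\not\equiv j\pmod n$, write $i=i_0+an$ and $j=j_0+a'n$ with $1\le i_0,j_0\le n$, and put
\[
x_{i,j}(t)=1+\varpi^{a'-a}tE_{i_0j_0}\qquad(t\in F).
\]
These elements have the following properties.
\begin{itemize}
\item $x_{i,j}(\varpi t)=x_{i,j+n}(t)=x_{i-n,j}(t)$.
\item $x_{i,j}(\OO)\subset I(1)$ if $i<j$.
\item If $i_1,\dots,i_m$ are pairwise incongruent modulo $n$, then $1+tE_{kl}\mapsto x_{i_k,i_l}(t)$ defines a homomorphism $\SL_m(F)\to G$.
\end{itemize}
The simple affine roots $\alpha_s$ are indexed by $s\in\Z/n\Z$.
The homomorphism $\varphi_{\alpha_s}$ is the one attached to the pair $(s,s+1)$.

\begin{thm}\label{thm:criterion}
Let $(b_s)_{s\in\Z}$ be an $n$-periodic sequence of non-negative integers such that $L=b_1+\dots+b_n>0$.
Let $c$ be a positive integer and put $N=ce+1$.
Assume that
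\begin{enumerate}
\item $p^c>NLq/p$,
\item the sum of any $3N$ consecutive terms of $(b_s)$ is at most $p-2$.
\end{enumerate}
Then no smooth representation of $\SL_n(F)$ over $C$ contains a non-zero $I(1)$-fixed vector which has type $b_s$ at $\alpha_s$ for all $s$.
\end{thm}

Suppose that $v$ is such a vector.
The group $T(\OO)$ acts on $v$ by a character.
The product of the coroots $\alpha_s^\vee$ is trivial, so $q-1$ divides $L$.
In particular $L>p-2$.
For $i<j$, put
\[
d(i,j)=b_i+b_{i+1}+\dots+b_{j-1}.
\]
Then $d(i,j)\le p-2$ implies $j-i<n$.
By (2), we have $3N<n$.

\begin{lem}\label{lem:short}
If $i<j$ and $d(i,j)\le p-2$, then the function $t\mapsto x_{j,i}(t)v$ on $R$ is a polynomial in $\sigma(t_0)$ of degree at most $d(i,j)q/p$.
\end{lem}
\begin{proof}
For $j=i+1$ this is Lemma~\ref{lem:rank one}.
Otherwise the indices $j,j-1,\dots,i$ are pairwise incongruent, and in this order they give a homomorphism $U_{j-i+1}(R)\to G$.
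We apply Proposition~\ref{prop:degree} with the bounds $b_{j-1}q/p,\dots,b_iq/p$.
The sum of two adjacent bounds is at most $(p-2)q/p$, so \eqref{eq:small} holds.
Hence the function has weight at most $d(i,j)q/p$.
Since $j<i+n$, we have $x_{j,i}(\varpi\OO)=x_{j,i+n}(\OO)\subset I(1)$.
So the function depends only on $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose $s$ with $b_s>0$ and put $r=\lfloor n/N\rfloor\ge3$.
Let $i_1<i_2<\dots<i_m$ be the $m=rN$ integers
\[
s+w(n+1)+uN\qquad(0\le w\le N-1,\ 0\le u\le r-1).
\]
They are pairwise incongruent modulo $n$, because the numbers $w+uN$ are distinct and lie between $0$ and $rN-1<n$.
The difference of two consecutive ones is $N$, except when $w$ increases, where it is $n+1-(r-1)N\le2N$.
Two such exceptional differences are never adjacent.
Hence $i_{k+2}-i_k\le3N$, and (2) gives
\begin{equation}\label{eq:two steps}
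d(i_k,i_{k+1})+d(i_{k+1},i_{k+2})\le p-2.
\end{equation}
We also have
\begin{equation}\label{eq:length}
i_1=s,\qquad i_m=s+(N-1)n+rN-1.
\end{equation}
In particular $i_m-i_1<Nn$, and so $d(i_1,i_m)\le NL$.

Consider the homomorphism $U_m(R)\to G$ attached to $i_m,i_{m-1},\dots,i_1$.
By Lemma~\ref{lem:short} and \eqref{eq:two steps}, Proposition~\ref{prop:degree} applies with the bounds $d(i_k,i_{k+1})q/p$.
Therefore $t\mapsto x_{i_m,s}(t)v$ has weight at most $NLq/p$, which is less than $p^c$ by (1).
It follows that
\[
x_{i_m,s}(p^c)v=v.
\]

Now we use that $F$ has characteristic zero.
We have $p^c=z\varpi^{ce}$ with $z\in\OO^\times$.
Put $j=s+rN-1$, so that $s+1<j<s+n$.
Since $ce=N-1$, \eqref{eq:length} gives $x_{i_m,s}(p^c)=x_{j,s}(z)$.
The stabilizer of $v$ is normalized by $T(\OO)$.
As $n\ge3$, it contains $x_{j,s}(z')$ for every unit $z'$, and hence the whole group $x_{j,s}(\OO)$.

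The stabilizer also contains $x_{s+1,j}(1)\in I(1)$.
The commutator of $x_{s+1,j}(1)$ and $x_{j,s}(t)$ is $x_{s+1,s}(t)$.
Thus $v$ is fixed by $x_{s+1,s}(\OO)$ and by $x_{s,s+1}(\OO)$, which generate $\varphi_{\alpha_s}(\SL_2(\OO))$.
By Definition~\ref{defn:type} (2), $\tau^{b_s}$ is trivial on $\kappa^\times$.
This is impossible since $0<b_s\le p-2<q-1$.
\end{proof}

\subsection{The group $\GL_n$}
Let $G=\GL_n(F)$.
If $q-1$ divides $L=b_1+\dots+b_n$, then there is a unique character $\chi_b$ of $T'$ such that $\chi_b\circ\alpha_s^\vee=\tau^{b_s}$ for all $s\in\Z/n\Z$.
Restricting to $\SL_n(F)$ and using \eqref{eq:adjunction}, we get the following.

\begin{cor}\label{cor:GLn}
Let $(b_s)$ be as in Theorem~\ref{thm:criterion} and assume that $q-1$ divides $L$.
If an $\HH$-module $M$ is generated by $\Xi_{\chi_b}$-eigenvectors, then $M\otimes_\HH\XX=0$.
\end{cor}

\begin{cor}\label{cor:generic}
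Assume that $q=p$ and $n\ge6e+4$.
Let $b_1,\dots,b_n$ be positive integers whose sum is $p-1$.
Then no simple module containing $\Xi_{\chi_b}$ occurs.
As $p\to\infty$, the proportion of the characters of $T'$ which have the form $\chi_b$ tends to $1/(n-1)!$.
\end{cor}
\begin{proof}
Take $c=2$, so that $N=2e+1$.
We have $3N<n\le p-1$.
Hence $NL=N(p-1)<p^2$, and any $3N$ consecutive terms omit a positive term of the period.
So Corollary~\ref{cor:GLn} applies.
The number of the sequences is $\binom{p-2}{n-1}$, while $T'$ has $(p-1)^{n-1}$ characters.
\end{proof}

Gro{\ss}e-Kl\"onne \cite[Theorems~A and B]{GK} constructs, over a finite coefficient field containing $\kappa$, an exact and fully faithful functor $M\mapsto V(M)$ from supersingular modules to representations of the absolute Galois group of $F$.
It preserves the dimension, and an $n$-dimensional module induced from a supersingular character is simple if and only if $V(M)$ is irreducible.

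\begin{cor}\label{cor:galois}
Let $p$ be odd, $c$ as in Theorem~\ref{thm:main} and $n\ge3(ce+1)q$.
Then there exists an irreducible $n$-dimensional Galois representation $V(M)$ such that $M$ is not contained in $\pi^{I(1)}$ for any smooth representation $\pi$ of $\GL_n(F)$.
\end{cor}
\begin{proof}
Put $N=ce+1$.
Let $b_s=1$ for $s\equiv3Nu\pmod n$ with $0\le u\le q-2$, and let $b_s=0$ otherwise.
Then $L=q-1$, and the assumptions of Theorem~\ref{thm:criterion} hold.
Exactly one of the gaps between consecutive non-zero terms in a period is larger than $3N$.
So the sequence has no period smaller than $n$, and the stabilizer of $\Xi_{\chi_b}$ has index $n$ in $\Omega(1)$.
This stabilizer is generated by $T(\kappa)$ and the scalar matrix $\varpi$.
In \eqref{eq:module}, take for $V$ a character with values in $\tau(\kappa)$.
We get an absolutely simple supersingular module $M$ of dimension $n$ which is defined over $\tau(\kappa)$.
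Then $V(M)$ is irreducible, and $M$ does not occur by Corollary~\ref{cor:GLn}.
\end{proof}

\subsection{Split groups}
Finally we prove Theorem~\ref{thm:main}.
Put $N=ce+1$.
Condition (1) of Theorem~\ref{thm:criterion} holds whenever $L\le2(q-1)$.
Since $p$ is odd, condition (2) holds for any sequence of zeros and ones in which the ones are at distance at least $3N$ from each other.

The rank is at least $6Nq>8$, so the root system is classical.
In each case we choose an element $\mu$ of the root lattice.
It gives a character $T(\kappa)\to\kappa^\times$, and we let $\chi$ be the restriction of $\tau\circ\mu$ to $T'$.
This $\chi$ will be non-trivial.
By subsection~\ref{subsec:supersingular}, it is enough to derive a contradiction from a non-zero $I(1)$-fixed $\Xi_\chi$-eigenvector $v$.

\subsubsection*{Type $A_{n-1}$}
Let $\omega_i$ be the fundamental weights and put
\[
\mu=\sum_{u=1}^{(q-1)/2}(\omega_{3Nu}+\omega_{n-3Nu}).
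\]
Each summand is in the root lattice.
The pairing of $\mu$ with the highest coroot is $q-1$, so $\chi\circ\alpha_0^\vee$ is trivial.
Hence $v$ has type $1$ at $\alpha_s$ for $s\equiv\pm3Nu$, $1\le u\le(q-1)/2$, and type $0$ at the other simple affine roots.
Here $L=q-1$.
Pulling back along the simply connected cover $\SL_n(F)\to G$, we get a contradiction with Theorem~\ref{thm:criterion}.

\subsubsection*{Types $B_n$, $C_n$ and $D_n$}
In the usual coordinates $\xi_1,\dots,\xi_n$ of the apartment, the simple affine roots are $\alpha_i=\xi_i-\xi_{i+1}$ for $1\le i<n$ together with
\[
(\alpha_0,\alpha_n)=
\begin{cases}
(1-\xi_1-\xi_2,\ \xi_n)&(B_n),\\
(1-2\xi_1,\ 2\xi_n)&(C_n),\\
(1-\xi_1-\xi_2,\ \xi_{n-1}+\xi_n)&(D_n).
\end{cases}
\]
The element
\[
\mu=\sum_{u=1}^{q-1}(\xi_1+\dots+\xi_{6Nu})
\]
is in the root lattice.
Its pairing with the coroot of the highest root is $q-1$ or $2(q-1)$.
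Hence $v$ has type $1$ at $\alpha_{6Nu}$ for $1\le u\le q-1$, and type $0$ at the other simple affine roots.
If $v$ has type $0$ at $\alpha_s$, then $n_s$ fixes $v$ by Lemma~\ref{lem:rank one}.
Therefore, if $v$ has type $b$ at an affine root $\beta$, it also has type $b$ at $s(\beta)$.

Define $y_k=\xi_{2k-1}$ for $1\le k\le\lceil n/2\rceil$, and $y_{n+1-k}=-\xi_{2k}$ for $1\le k\le\lfloor n/2\rfloor$.
The roots $y_k-y_l$ $(k\ne l)$ form a Levi subsystem of type $A_{n-1}$.
We get a homomorphism $\SL_n(F)\to G$ under which the simple affine roots of $\SL_n$ correspond to
\begin{align*}
\beta_k&=\alpha_{2k-1}+\alpha_{2k}&&(1\le k<\lceil n/2\rceil),&
\beta_{\lceil n/2\rceil}&=\xi_{n-1}+\xi_n,\\
\beta_{n-k}&=\alpha_{2k}+\alpha_{2k+1}&&(1\le k<\lfloor n/2\rfloor),&
\beta_0&=1-\xi_1-\xi_2.
\end{align*}
These are positive affine roots of $G$.
So the pro-$p$-Iwahori subgroup of $\SL_n(F)$ is mapped into $I(1)$ and fixes $v$.

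The roots $\beta_k$ and $\beta_{n-k}$ in the left column are the images of $\alpha_{2k}$ under the reflections in $\alpha_{2k-1}$ and $\alpha_{2k+1}$, where $v$ has type $0$.
The root $\beta_{\lceil n/2\rceil}$ is $\alpha_n$ or the image of $\alpha_{n-1}$ under the reflection in $\alpha_n$.
The root $\beta_0$ is $\alpha_0$ or the image of $\alpha_1$ under the reflection in $\alpha_0$.
Consequently $v$ has type $1$ at $\beta_k$ for $k\equiv\pm3Nu\pmod n$, $1\le u\le q-1$, and type $0$ at the other $\beta_k$.
Since $n\ge6Nq$, the ones are at distance at least $3N$ from each other, and $L=2(q-1)$.
This contradicts Theorem~\ref{thm:criterion}, and Theorem~\ref{thm:main} is proved.
\qed

\end{document}
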